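\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fut}{Fut}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\pr}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\V}{\mathcal V}
\newcommand{\Hh}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
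\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\ce}{\mathrm{c}}

\title[Adiabatic limits of extremal metrics]{Adiabatic limits of extremal metrics on holomorphic submersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give necessary and sufficient conditions for a relatively K\"ahler metric on a holomorphic submersion, together with a K\"ahler metric on the base, to be an adiabatic limit of extremal metrics on the total space. This extends the existence theorem of Dervan and Sektnan. The fibres may be extremal rather than of constant scalar curvature, their automorphism groups may jump in dimension, and automorphisms of the base need not lift. The last hypothesis cannot simply be deleted, and we find the finite dimensional condition that replaces it.

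We also prove a Hitchin--Kobayashi correspondence for submersions which need not be isotrivial: an extremal symplectic connection exists exactly when the bundle of fibrewise holomorphic vector fields is a direct sum of slope stable bundles.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a slope stable vector bundle over a manifold with a constant scalar curvature K\"ahler (cscK) metric and no holomorphic vector fields. Hong \cite{Hong1} proved that $\pr(F)$ carries cscK metrics in the classes which make the fibres small. His hypothesis on $F$ is algebraic, and it enters the proof through the Hermite--Einstein metric. Dervan and Sektnan \cite{DS} found the equation which plays this part on a general holomorphic submersion $\pi:X\to B$. They call its solutions optimal, or more generally extremal, symplectic connections. Their main theorem \cite[Theorem 1.3]{DS} builds extremal metrics on $X$ from a twisted extremal metric on $B$, under four hypotheses:
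\begin{enumerate}[(a)]
\item the metrics on the fibres are cscK;
\item the automorphism groups of the fibres have constant dimension;
\item there is an extremal symplectic connection, invariant under a certain torus;
\item the automorphisms of $B$ which fix the moduli map lift to $X$.
\end{enumerate}
They ask whether extremal fibres can be allowed in (a), and conjecture that the existence of an optimal symplectic connection is an algebraic condition. Ortu \cite{Ortu}, who extended their theorem to certain semistable fibres, records the removal of (b) and of (d) as open problems.

In this paper we allow extremal fibres, remove (b), make (c) algebraic, and determine what must replace (d).

\subsection{Optimal symplectic connections}
Let $\eta$ be a K\"ahler form on $B$, and let $\omega$ be a closed real $(1,1)$-form on $X$ which is K\"ahler on the fibres. We call $(\eta,\omega)$ a \emph{pair}. The scalar curvature of $k\eta+\omega$ expands as
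$$S(k\eta+\omega)=S_\V+k^{-1}S_1+O(k^{-2}),$$
where $S_\V$ is the scalar curvature of the fibres. We say that $\omega$ is \emph{relatively extremal} if the fibrewise $(1,0)$-gradient $\xi$ of $S_\V$ is a holomorphic vector field on $X$. The relatively cscK case is $\xi=0$.

For such an $\omega$, let $\fg$ be the sheaf on $B$ of vertical holomorphic vector fields which commute with $\xi$ and have a zero on each fibre. We shall see that $\fg$ is a vector bundle even when (b) fails. Its real potentials of fibrewise mean zero form a bundle $E$, and we write $p$ for the fibrewise $L^2$-projection to $E$. Extending the definitions of \cite{DS}, we call $\omega$ an \emph{extremal symplectic connection} if $p(S_1)$ is the potential of a holomorphic vector field on $X$, and an \emph{optimal symplectic connection} if $\xi=0$ and $p(S_1)=0$.

\begin{theorem}\label{thm:HK}
Let $\omega$ be relatively extremal, and measure slopes using $[\eta]$.
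\begin{enumerate}[(i)]
\item The class $[\omega]$ contains an extremal symplectic connection with the same field $\xi$ if and only if $\fg$ is a direct sum of slope stable bundles.
\item If $\xi=0$, then $[\omega]$ contains an optimal symplectic connection if and only if $\fg$ is slope polystable and $\lim_{k\to\infty}k\Fut_k(W)=0$ for every global section $W$ of the centre of $\fg$. Here $\Fut_k$ is the Futaki invariant of $k[\eta]+[\omega]$, divided by the volume.
\end{enumerate}
\end{theorem}

\noindent This proves \cite[Conjecture 1.1]{DS}, with an explicit stability condition. For isotrivial fibrations without vertical automorphisms, a correspondence of this kind is due to McCarthy \cite{McCarthy}, and rests on the one for principal bundles \cite{AB}. Uniqueness is proved in \cite{DS3,Hallam}. We do not compare our condition with the stability of fibrations introduced in \cite{DS2}.

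\subsection{Extremal metrics on fibrations}
The form $\omega$ determines a semipositive Weil--Petersson form $\alpha$ on $B$, recalled in Section \ref{sec:prelim}. Let $\fp$ be the space of holomorphic vector fields on $B$ which have a zero and lie in the kernel of $\alpha$. We call $\eta$ \emph{twisted extremal} if $S(\eta)-\Lambda_\eta\alpha$ is the potential of an element of $\fp$. We first give the result in which (d) is kept.

\begin{theorem}\label{thm:lift}
Suppose that $\omega$ is relatively extremal, that $\fg$ is a direct sum of slope stable bundles, and that $\eta$ is twisted extremal. If every element of $\fp$ lifts to a holomorphic vector field with zeros on $X$, then $k[\eta]+[\omega]$ contains an extremal metric for all $k\gg0$.
\end{theorem}

\noindent This contains \cite[Theorem 1.3]{DS}, which in turn extends \cite{Hong1,Fine,Bronnle,DS1}. Extremal fibres had been treated for special toric bundles by a generalised Calabi construction \cite{ACGT}. The theorem is false without the lifting hypothesis: in Example \ref{ex:nolift} all the other hypotheses hold and $X$ has no extremal metric in any class.

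Now let $(\eta,\omega)$ be any pair. After adding to $\omega$ the $\ddb$ of a function on $B$, we may assume that the $(1,1)$-form $\pi_*\omega^{m+1}$ is $\eta$-harmonic, where $m$ is the fibre dimension. We then call the pair \emph{normalised}. Let $K$ be the compact group generated by the real holomorphic vector fields with zeros which preserve $\eta$ and $\omega$, and let $T\subset K$ be a maximal torus with Lie algebra $\ft$. For a $T$-invariant K\"ahler metric $\Omega$, let $e(\Omega)$ be the part of $S(\Omega)$ orthogonal to the constants and the potentials of $\ft$. We call $\Omega$ \emph{$T$-extremal} if $e(\Omega)=0$. Let $\cP$ be the finite dimensional space of real $T$-invariant potentials, of mean zero, of elements of $\fp$.

We say that K\"ahler metrics $\Omega^k$ have \emph{adiabatic limit} $(\eta,\omega)$ if
$$\Omega^k=k\,\Phi_k^*\eta+\omega+\ddb\varphi_k,\qquad \sup_X\big(|d\varphi_k|+|\ddb\varphi_k|\big)\to0,$$
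where the norms are those of $k\eta+\omega$, and $\Phi_k$ is the time one gradient flow of some $h_k\in\cP$ with $h_k\to0$. Our main result is the following.

\begin{theorem}\label{thm:main}
For a normalised pair $(\eta,\omega)$ the following are equivalent.
\begin{enumerate}[(i)]
\item There are $T$-extremal metrics $\Omega^k$, for all $k\gg0$, with adiabatic limit $(\eta,\omega)$.
\item There are such metrics for some sequence $k\to\infty$.
\item The pair satisfies these four conditions:
\begin{enumerate}[(A)]
\item $\omega$ is relatively extremal;
\item $S(\eta)-\Lambda_\eta\alpha$ is a potential of the projection to $B$ of an element of $\ft$;
\item $\omega$ is an extremal symplectic connection;
\item $\int_Xh\,e(k\eta+\omega)\,d\nu=O(k^{-3})$ for all $h\in\cP$, where $d\nu$ is the volume form of $k\eta+\omega$, scaled to have mass one.
\end{enumerate}
\end{enumerate}
\end{theorem}

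\noindent Given (A) and (B), the integral in (D) is $O(k^{-2})$. So (D) asks for the vanishing of one linear functional on $\cP$. For projectivisations of stable bundles, sufficient conditions of this type were found by Hong \cite{Hong2} and Lu--Seyyedali \cite{LS}, and we use their idea of first solving the equation modulo $\cP$.

Our results concern smooth limits, and as in \cite{DS} the smooth form $\omega$ is part of the data. We do not treat families of extremal manifolds which admit no smooth relatively extremal form, nor the semistable fibres of \cite{Ortu}. Condition (C) is not necessary for the mere existence of extremal metrics in adiabatic classes, as Ortu and Sektnan \cite{OS} have shown.

The proof of Theorem \ref{thm:HK} rests on the fact that symplectic parallel transport preserves $E$. This splits the equation into a Hermite--Einstein equation and a linear one. For Theorem \ref{thm:main}, the difficulty is that when (b) fails the fibrewise Lichnerowicz operator has arbitrarily small positive eigenvalues, so the power series method of \cite{Hong1,Fine,DS} is unavailable. We use instead a continuity method. It is based on an estimate for the Lichnerowicz operator of $X$, weighted by an approximate Green's function of $B$, which gives pointwise bounds with the loss of only a small power of $k$.

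\vspace{4mm}\noindent{\bf Outline:} Section \ref{sec:prelim} collects the identities we need. Section \ref{sec:osc} proves Theorem \ref{thm:HK}, reduces Theorem \ref{thm:lift} to Theorem \ref{thm:main}, and gives examples. Section \ref{sec:approx} constructs approximate solutions and proves the linear estimates. Section \ref{sec:nonlinear} proves Theorem \ref{thm:main}.

\vspace{4mm}\noindent{\bf Notation:} The manifolds $X$ and $B$ are compact, connected and K\"ahler, the fibres $X_b$ are connected, and $n=\dim B\geq1$. Pullbacks by $\pi$ are omitted. We put $\eps=k^{-1}$ and $\Omega_\eps=\eps^{-1}\eta+\omega$. The subscripts $\eps$, $\V$ and $\Hh$ mark objects associated with $\Omega_\eps$, with the fibres and with the horizontal distribution. The fibrewise mean of a function $\phi$ is $\phi_B$, and $d\nu_0$ is the multiple of $\omega^m\wedge\eta^n$ of mass one.

\section{Preliminaries}\label{sec:prelim}

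\subsection{Extremal metrics}
General references are \cite{Sz,FM}. Let $\Omega=ig_{j\bar k}dz^j\wedge d\bar z^k$ be a K\"ahler metric on $X$. We write $d\nu$ for its volume form of mass one, and $(\cdot,\cdot)$, $\|\cdot\|$ for the $L^2(d\nu)$ product and norm. Our conventions are
$$\Ric=-\ddb\log\det g,\qquad\Delta=g^{j\bar k}\partial_j\partial_{\bar k},\qquad\nabla\phi=g^{j\bar k}\phi_{\bar k}\partial_j,\qquad D\phi=\db\nabla\phi .$$
Lowering an index identifies $D\phi$ with the symmetric tensor $\phi_{\bar j\bar k}$. A holomorphic vector field has the form $\nabla\phi$ exactly when it has a zero, and the potential $\phi$ can be taken real exactly when $\Im\nabla\phi$ is Killing. We regard the Lie algebra of a torus of Hamiltonian isometries as a space of such fields. The Lichnerowicz operator $L=D^*D$ is
\begin{equation}\label{eq:lich}
L\phi=\Delta^2\phi+\langle\Ric,\ddb\phi\rangle+(\nabla\phi)(S).
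\end{equation}
Its imaginary part is a constant multiple of the Poisson bracket with $S$.

Given such a torus $T$, write $S=\Theta+e$, where $\Theta$ is the projection of $S$ to the potentials of $\ft$, constants included. The field $\nabla\Theta$ is the same for all $T$-invariant metrics in the class \cite{FM}. So along a path of invariant metrics whose potentials have velocity $\psi$, we have $\dot e=-L\psi+(\nabla\psi)(e)$. Hence, for every complex function $\zeta$,
\begin{equation}\label{eq:var}
\frac d{dt}\int\bar\zeta\,e\,d\nu=-(D\psi,D\zeta)-(e\nabla\psi,\nabla\zeta).
\end{equation}

We shall apply the usual rule for changing a holomorphy potential to arbitrary functions. Let $\Omega=\Omega'+\ddb\varphi$, and put $\cI\zeta=\zeta+(\nabla'\zeta)(\varphi)$. Differentiating gives
\begin{equation}\label{eq:transfer}
\nabla\cI\zeta=\nabla'\zeta+\cC(D'\zeta),\qquad D\cI\zeta=D'\zeta+\db\,\cC(D'\zeta),
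\end{equation}
where $\cC(U)^l=g^{l\bar k}U^j_{\bar k}\varphi_j$. If $\varphi$ moves with velocity $\psi$, then \eqref{eq:var} becomes
\begin{equation}\label{eq:var2}
\frac d{dt}\int\overline{\cI\zeta}\,e\,d\nu=-(D\psi,D\cI\zeta)-(e\nabla\psi,\cC(D'\zeta)).
\end{equation}

\subsection{Submersions}
Let $(\eta,\omega)$ be a pair and $z^i$ local coordinates on $B$. Let $v_i$ be the horizontal lift of $\partial/\partial z^i$, and write $V^\#=V^iv_i$. Put
$$\omega_\Hh=ic_{i\bar j}dz^i\wedge d\bar z^j,\qquad c=\eta^{i\bar j}c_{i\bar j},\qquad A_i=\db_\V v_i,\qquad A(V)=V^iA_i .$$
Since $\omega$ is closed, parallel transport is symplectic. In particular $v_i$ commutes with taking fibrewise means. Moreover $[v_i,v_j]=0$, and $[v_i,\bar v_j]$ is a constant multiple of the fibrewise Hamiltonian field of $c_{i\bar j}$. The derivative of the complex structure of the fibres along $v_i$ is a constant multiple of $A_i$. The Weil--Petersson form is
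$$\alpha=i\langle A_i,A_j\rangle_B\,dz^i\wedge d\bar z^j ,$$
so the fields $V\in\fp$ satisfy $A(V)=0$.

The horizontal part of $\Omega_\eps$ is $\eps^{-1}\gamma$, where $\gamma=\eta+\eps\omega_\Hh$. For a function $\phi$ put $y^i=\gamma^{i\bar j}\bar v_j\phi$. Then $\nabla_\eps\phi=\nabla_\V\phi+\eps y^iv_i$. The forms $\db v_i$ take vertical values, and the two mixed blocks of the symmetric tensor $D_\eps\phi$ have equal norm. Therefore
\begin{equation}\label{eq:blocks}
|D_\eps\phi|^2=|D_\V\phi+\eps y^iA_i|^2+2\eps|\db_\V y|_\gamma^2+\eps^2|\db_\Hh y|_\gamma^2 .
\end{equation}
We call these terms the vertical, mixed and horizontal blocks.

\begin{lemma}\label{lem:ident}
\begin{enumerate}[(i)]
\item $S(\Omega_\eps)$ is smooth in $\eps$ up to $\eps=0$, and $S_1=S(\eta)-2\Delta_\V c-\eta^{i\bar j}\langle A_i,A_j\rangle$. In particular $(S_1)_B=S(\eta)-\Lambda_\eta\alpha$.
\item $D_\V^*A_i=v_iS_\V$.
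\item Let $W=V^\#+\nabla_\V u$ with $V$ holomorphic, and put $\theta_l=\bar v_lu-c_{j\bar l}V^j$. Then
$$W\lrcorner\,\omega=i(\db u-\theta_l\,d\bar z^l),\qquad\db_\V W=A(V)+D_\V u,\qquad\db_{\bar v_l}W=\nabla_\V\theta_l .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\rho$ be the curvature form of the relative anticanonical bundle. Then $\Ric\Omega_\eps=\rho+\Ric\eta-\ddb\log(\gamma^n/\eta^n)$, and the trace is $\Lambda_\V+\eps\Lambda_\gamma$. This gives smoothness, and $S_1=S(\eta)+\Lambda_\eta\rho_\Hh-\Delta_\V c$, which is the expansion of \cite{DS}. We conclude by Schumacher's identity $\rho_{i\bar j}=-\Delta_\V c_{i\bar j}-\langle A_i,A_j\rangle$ \cite{Sch}, whose proof we recall. Use Greek indices for fibre coordinates, chosen so that at a given point the coefficients of $\omega$ satisfy $g_{\alpha\bar\beta}=\delta_{\alpha\beta}$, $dg_{\alpha\bar\beta}=0$ and $g_{i\bar\beta}=0$. Differentiating $c_{i\bar j}=g_{i\bar j}-g^{\alpha\bar\beta}g_{i\bar\beta}g_{\alpha\bar j}$ twice gives $\Delta_\V c_{i\bar j}=\sum_\beta\partial_i\partial_{\bar j}g_{\beta\bar\beta}-\langle A_i,A_j\rangle$, and the sum is $-\rho_{i\bar j}$.

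(ii) Let $f$ be a function on $B$ and $\phi$ a function on $X$. As $\eps\to0$, the product $(D_\eps(\eps^{-1}f),D_\eps\phi)$ tends to $\int\langle A(\nabla f),D_\V\phi\rangle d\nu_0$ by \eqref{eq:blocks}. By \eqref{eq:lich}, $L_\eps(\eps^{-1}f)$ tends to $(\nabla f)^\#S_\V$. Now compare the two.

(iii) The first two formulae follow from the definitions. For the third, apply $\db$ to the first and evaluate on $\bar v_l$ and a vertical vector, noting that $\db W$ takes vertical values.
\end{proof}

The next lemma takes the place of hypothesis (b). Let $\ell(b)$ be the least positive eigenvalue of $L_\V$ on $X_b$.

\begin{lemma}\label{lem:loj}
There is a proper analytic subset of $B$ over whose complement $B^\circ$ the spaces $\ker D_\V$ form a vector bundle, with local frames annihilated by the $\bar v_j$. Moreover $\ell^{-a}\in L^1(B)$ for some $a\in(0,1]$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the holomorphic extension of the vertical tangent bundle by $\cO_X$ with $\db(Y,\phi)=(\db Y,\db\phi+i\,Y\lrcorner\,\omega)$. Then $H^0(X_b,\mathcal A)$ is the kernel of $D_\V$ on $X_b$, and a local holomorphic section of $\pi_*\mathcal A$ satisfies $\bar v_j\phi=0$. Grauert's theorem gives the first claim. Also $\db_\V(\nabla_\V\phi,\phi)=(D_\V\phi,0)$, so $\ell(b)^{1/2}$ is at least the least positive singular value of $\db$ on sections of $\mathcal A|_{X_b}$.

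Near a fibre $X_{b_0}$ there is a smooth retraction to $X_{b_0}$ whose fibres are complex submanifolds \cite[Proposition 9.5]{Voisin}. Using a partition of unity on $X_{b_0}$, identify $\mathcal A$ with the pullback of $\mathcal A|_{X_{b_0}}$, holomorphically along these submanifolds. The fibrewise $\db$-operators become operators $H^1\to L^2$ on $X_{b_0}$. By integrability they commute with $\partial/\partial\bar z^j$, so they depend holomorphically on $b$. At $b_0$ the kernel is finite dimensional and the range is closed. Taking a Schur complement, the family is equivalent near $b_0$ to the direct sum of an isomorphism and a holomorphic family $Q_b$ with finite dimensional domain. Let $f\not\equiv0$ be a minor of $Q_b$ whose size is the generic rank, with $f=1$ if that rank is zero. Then $\ell\geq c_0|f|^2$ for some $c_0>0$, and small negative powers of $|f|$ are locally integrable.
\end{proof}

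\subsection{Expansion of the extremal operator}\label{sec:expansion}
Let $T\subset K$ be a torus. An element $W\in\ft$ has an $\Omega_\eps$-potential $\eps^{-1}h+f+u$, where $h$ and $f$ are functions on $B$ and $u_B=0$. Then $W=V^\#+\nabla_\V u$ with $V=\nabla h$. If $W$ is vertical, the $v_i$ annihilate its potential, so we may take $h=f=0$. Thus the potentials of $\ft$ have a basis
$$1,\qquad u_a,\qquad h_j+\eps(f_j+u_j),$$
where the $u_a$ belong to vertical fields, and this basis remains independent at $\eps=0$. Hence $e(\Omega_\eps)=e_0+\eps e_1+O(\eps^2)$ is smooth in $\eps$. As $(S_\V)_B$ is constant, $(e_0)_B=0$.

Suppose (A) holds. By Lemma \ref{lem:ident}(iii), $v_iS_\V=0$, so $S_\V$ is a real $K$-invariant potential of $\xi$ for every $\Omega_\eps$. If $\xi\in\ft$, then $e_0=0$, and $e_1$ is the part of $S_1$ orthogonal to $1$, the $u_a$ and the $h_j$. A real $K$-invariant holomorphy potential belongs to every maximal torus. So when $T$ is maximal,
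\begin{equation}\label{eq:ABC}
\text{(A)}\iff e_0=0,\qquad\text{and given (A),}\quad\text{(B)}\iff(e_1)_B=0,\quad\text{(C)}\iff p(e_1)=0 .
\end{equation}

\section{Optimal symplectic connections}\label{sec:osc}

In this section $\omega$ is relatively extremal. By Lemma \ref{lem:ident}(ii),
\begin{equation}\label{eq:harm}
A_i\text{ is orthogonal to the image of }D_\V\text{ on each fibre.}
\end{equation}
So if $V^\#+\nabla_\V u$ is holomorphic, then $A(V)=0$ and $D_\V u=0$. Conversely, if $V\in\fp$, the flow of $\Re V^\#$ maps fibres biholomorphically to fibres. Thus, under (d), $\fp$ is the Lie algebra of the automorphism group of the moduli map, and Theorem \ref{thm:lift} does include the theorem of \cite{DS}.

\subsection{The bundle of holomorphy potentials}
Call a function \emph{$\xi$-invariant} if it is annihilated by $\Im\xi$. The operator $L_\V$ is real on such functions.

\begin{proposition}\label{prop:E}
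The smooth real $\xi$-invariant functions with $u_B=0$ and $D_\V u=0$ are the sections of a bundle $E$ of Lie algebras of compact type. Over $B^\circ$, its fibre consists of all such functions on $X_b$. It has the following properties.
\begin{enumerate}[(i)]
\item Parallel transport preserves $E$ and its splitting $E^\ce\oplus E^\sss$ into centre and semisimple part. The map $\nabla_\V$ identifies $(E^\C,\bar v_j)$ with $\fg$.
\item The curvature of $E$ is a nonzero constant times $\{p(c_{i\bar j}),\cdot\}$.
\item The positive endomorphism $P=-p\Delta_\V$ of $E$ is parallel and preserves the splitting, and $p(S_1)^\sss=2P(p(c)^\sss)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Subtracting fibrewise means, and averaging over the torus generated by $\Im\xi$, both commute with $\bar v_j$. So by Lemma \ref{lem:loj}, $E^\C$ is a bundle over $B^\circ$ preserved by the $\bar v_j$. It is closed under conjugation, so the $v_i$ preserve it too. A loop in $B$ based at $b\in B^\circ$ is a $C^1$-limit of loops in $B^\circ$. Hence the holonomy group preserves $E_b$, and parallel transport extends $E$ over $B$. By continuity its sections are as stated. It is closed under the Poisson bracket, for which the $L^2$-product is invariant. Together with Lemma \ref{lem:ident}(iii), this gives (i).

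The curvature acts as a multiple of $\{c_{i\bar j},\cdot\}$ and preserves $E^\C$. So for $u\in E_b$, the bracket $\{c_{i\bar j}-p(c_{i\bar j}),u\}$ lies in $E_b^\C$. It is also orthogonal to $E_b^\C$, by invariance of the product. Hence it vanishes, which proves (ii).

Trivialise $X$ symplectically along a path. A function $u\in E_b$ remains a holomorphy potential along the path, so its Hamiltonian flow preserves the $A_i$. The derivative of $\int_{X_b}|\nabla_\V u|^2$ along the path is a linear combination of the numbers $\int_{X_b}\langle A_i,\db u\otimes\db u\rangle$ and their conjugates. These vanish by \eqref{eq:harm}, because $2\,\db u\otimes\db u=D_\V(u^2)$. So $P$ is parallel. It commutes with brackets by $E$, so it preserves the splitting. Finally, a function which commutes with $E_b$ is orthogonal to $E_b^\sss$ and to $\Delta_\V E_b^\sss$, as these are spanned by brackets with elements of $E_b$. Applying this to $\langle A_i,A_j\rangle$ and $c-p(c)$ in Lemma \ref{lem:ident}(i) gives (iii).
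\end{proof}

In particular $\omega$ is an extremal symplectic connection exactly when $p(S_1)$ is parallel.

\subsection{Deformations of a pair}
Let $h$ be a real potential of some $V\in\fp$, and let $u$ be a section of $E$. For $x=(h,u)$ put
$$\hat x=\eps^{-1}h+u,\qquad W_x=V^\#+\nabla_\V u .$$
Since $\db_\V W_x=0$, the flow $\Psi_t$ of $\Re W_x$ maps fibres biholomorphically to fibres. It preserves $\xi$ and covers a holomorphic flow $\Phi_t$ on $B$. Define
$$\eta_t=\Phi_t^*\eta,\qquad\omega_t=\omega+\ddb\int_0^t\Psi_\tau^*u\,d\tau .$$
The potentials of $\eps^{-1}\eta_t+\omega_t$ then have velocity $\Psi_t^*\hat x$.

\begin{lemma}\label{lem:flow}
The form $\omega_t$ agrees with $\Psi_t^*\omega$ on the fibres. It is relatively extremal with the same field $\xi$, its bundle of potentials is $\Psi_t^*E$, and its Weil--Petersson form is $\Phi_t^*\alpha$.
\end{lemma}

\begin{proof}
The one-forms $\Psi_t^*(\Re W_x\lrcorner\,\omega)$ and $\Re(i\db\Psi_t^*u)$ agree on the fibres. Their differentials are the $t$-derivatives of $\Psi_t^*\omega$ and $\omega_t$. So $\Psi_t^*\omega-\omega_t=d\beta$, where $\beta$ vanishes on the fibres. This proves all but the last claim. It also shows that the horizontal lifts for the two forms differ by fibrewise Hamiltonian fields. Hence the tensor $A$ of $\omega_t$ differs from $\Psi_t^*A$ by an element of the image of $D_\V$. Both satisfy \eqref{eq:harm}, so they are equal.
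\end{proof}

Fix a torus $T\subset K$ with $\xi\in\ft$. Let $\cE$ be the space of $T$-invariant sections of $E$, and define $\cP$ using $T$. For $x\in\cP\oplus\cE$ the flow commutes with $T$, and by Lemma \ref{lem:flow} it preserves the condition $(e_1)_B=0$. We regard $\db W_x$ as a $(0,1)$-form on $B$ with values in vertical fields, and define
$$q(x,x')=2\Re\int\langle\db W_x,\db W_{x'}\rangle\,d\nu_0,\qquad\cF(x)=\lim_{\eps\to0}\eps^{-1}\int\hat x\,e(\Omega_\eps)\,d\nu .$$
The limit exists if $h=0$ or $(e_1)_B=0$. On $\cE$, we have $\cF(u)=\int ue_1\,d\nu_0$, and $q$ is the Dirichlet form defined by $P$ and the connection, so it belongs to an elliptic operator. Given (A) and (B), conditions (C) and (D) together say that $\cF=0$. We write $\cF_t$ for the functional of $(\eta_t,\omega_t)$.

\begin{lemma}\label{lem:hess}
Let $x=(h,u)$ and $x'=(h',u')$ lie in $\cP\oplus\cE$.
\begin{enumerate}[(i)]
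\item $D_\eps\hat x=O(\sqrt\eps)$ and $\Re(D_\eps\hat x,D_\eps\hat x')=\eps q(x,x')+O(\eps^2)$.
\item If $h=h'=0$, or if $(e_1)_B=0$ and $p(e_1)=0$, then along the flow of $x$ we have $\frac d{dt}\big|_{t=0}\cF_t(\Psi_t^*x')=-q(x,x')$.
\item If the pair is normalised, $T$ is maximal and $q(x,x)=0$, then $W_x\in\ft$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding $\gamma^{-1}$ gives $\nabla_\eps\hat x=W_x+\eps\eta^{i\bar l}\theta_lv_i+O(\eps^2)$, with $\theta_l$ as in Lemma \ref{lem:ident}(iii). So the vertical and horizontal blocks of $D_\eps\hat x$ are $O(\eps)$, and the mixed block gives (i).

Since $\db^2W_x=0$ and $\db_\V W_x=0$, the fields $\db_{\bar v_l}W_x=\nabla_\V\theta_l$ are holomorphic on the fibres. They are also $\xi$-invariant. So $\theta_l$ is the sum of a section of $E^\C$ and a function on $B$. By \eqref{eq:var},
$$\frac d{dt}\Big|_{t=0}\int\Psi_t^*\hat x'\,e\,d\nu=-\Re(D_\eps\hat x,D_\eps\hat x')+\int e\,\Re(W_x-\nabla_\eps\hat x)(\hat x')\,d\nu .$$
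The last integral is $-\eps\int e_1\Re(\eta^{i\bar l}\theta_l\partial_ih')\,d\nu_0+O(\eps^2)$. Under either hypothesis of (ii) this is $O(\eps^2)$.

In (iii), $W_x$ is holomorphic and the $\theta_l$ are functions on $B$. Lemma \ref{lem:ident}(iii) then shows that the Lie derivative of $\omega$ along $\Im W_x$ is pulled back from $B$. The Killing field $\Im V$ preserves the harmonic form $\pi_*\omega^{m+1}$, so this Lie derivative vanishes. Also $W_x$ has a zero on the fibre over any zero of $V$. So $W_x$ lies in the Lie algebra of $K$, and it commutes with $T$.
\end{proof}

\subsection{The Hitchin--Kobayashi correspondence}
A smooth family of compact real forms of a bundle of semisimple Lie algebras determines a Hermitian metric, through the Killing form. The following lemma is a variant of the correspondence for principal bundles \cite{AB}.

\begin{lemma}\label{lem:YM}
Let $\fs$ be a holomorphic bundle of semisimple Lie algebras which, as a vector bundle, is a direct sum of stable bundles. Then $\fs$ has a family of compact real forms whose Chern connection has parallel mean curvature.
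\end{lemma}

\begin{proof}
Write $\fs$ as a sum of polystable bundles of distinct slopes, and give each a Hermite--Einstein metric \cite{UY}. Every tensor bundle is then a sum of Hermite--Einstein bundles, graded by slope. By the Bochner formula, a holomorphic tensor has no component of negative slope, and its component of slope zero is parallel. So the bracket is $m_0+m_+$, where $m_0$ is a parallel Lie bracket and $m_+$ has components of positive slope. The discriminant of the Killing form trivialises a power of $\det\fs$. It therefore has slope zero, and equals the discriminant for $m_0$. Thus $m_0$ is semisimple.

The nonzero component $m_a$ of $m_+$ of least slope $a$ is a $2$-cocycle for $m_0$, hence a coboundary by Whitehead's lemma. Its primitive $\beta$ of least norm is the image of $m_a$ under a parallel map preserving slopes. So $\beta$ is a holomorphic endomorphism of slope $a>0$, and is nilpotent. Conjugating the bracket by $1\pm\beta$ removes $m_a$ and otherwise changes only components of larger slope. After finitely many steps we obtain a metric with parallel mean curvature for which the bracket is parallel.

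The holonomy group is now a relatively compact group of automorphisms of $\fs_b$, so it preserves a compact real form. Extend this form by parallel transport. The connection preserves the associated metric and is compatible with $\db$, so it is the Chern connection of that metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HK}]
Let $\fs=[\fg,\fg]$. By Proposition \ref{prop:E}, the centre of $\fg$ is unitary flat, and the connection on $\fs$ is the Chern connection of the compact form $i\nabla_\V E^\sss$. Its mean curvature is parallel, or zero, exactly when $p(S_1)^\sss$ is. A bundle with parallel mean curvature is a sum of Hermite--Einstein bundles, which are polystable. This proves that the conditions on $\fg$ are necessary.

Conversely, suppose that $\fg$ is a sum of stable bundles. Then so is $\fs$, by the Krull--Schmidt theorem. By the Cartan decomposition, the compact forms given by Lemma \ref{lem:YM} are obtained from the present ones by the time one flow $\Psi_1$ of a unique smooth section of $E^\sss$. Replacing $\omega$ by $\omega_1$, we may assume that $p(S_1)^\sss$ is parallel.

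Let $T$ be the torus whose potentials are the parallel sections of $E^\ce$. It fixes all sections of $E$, and $\xi\in\ft$. Since $e_1$ is orthogonal to these parallel sections, there is a section $u$ of $E^\ce$ with $q(u,u')=\cF(u')$ for all sections $u'$ of $E^\ce$. The flow of $u$ acts trivially on $\fg$. So it does not change the compact form of $\fs$, and $\Psi_t^*u$, $\Psi_t^*u'$ are potentials of fields independent of $t$. The value of $q$ on them is also independent of $t$, as one sees by pulling back by $\Psi_t$. Applying Lemma \ref{lem:hess}(ii) at each time gives
$$\cF_1(\Psi_1^*u')=\cF(u')-q(u,u')=0 .$$
So for $\omega_1$ the central part of $p(S_1)$ is parallel as well. This proves (i).

For (ii), let $u$ be a parallel section of $E^\ce$. The corresponding fields span the global sections of the centre of $\fg$, and
$$\Fut_k(\nabla_\V u)=k^{-1}\int uS_1\,d\nu_0+O(k^{-2}).$$
So the condition on $\Fut_k$ is necessary. If both conditions hold, take the extremal symplectic connection given by (i). The eigenvalues of the mean curvature are proportional to the slopes of the summands of $\fs$, so they vanish, and $p(S_1)$ is central. Taking $u=p(S_1)$ above gives $p(S_1)=0$.
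\end{proof}

\subsection{Lifting automorphisms}

\begin{lemma}\label{lem:lift}
Suppose that a normalised pair satisfies (A) and (C), and that $T$ is maximal. If $h\in\cP$ and $\nabla h$ lifts to a holomorphic field with zeros on $X$, then $\nabla h$ lifts to an element of $\ft$.
\end{lemma}

\begin{proof}
Average the lift over $T$. Its potential is then $\eps^{-1}h+f+u+iu'$, with $f$ a complex function on $B$ and $u,u'\in\cE$. Put $x=(h,u)$. We have $\|D_\eps(\hat x+iu')\|=\|D_\eps f\|=O(\eps)$. By \eqref{eq:lich} and invariance, there is a universal constant $c_0$ with
$$\|D_\eps(\hat x+iu')\|^2=\|D_\eps\hat x\|^2+\|D_\eps u'\|^2+c_0\int e\,\Im(\nabla_\eps\hat x)(u')\,d\nu .$$
Now $\Im(\nabla_\eps\hat x)(u')=\Im W_x(u')+O(\eps)$, and $\Im W_x(u')$ is a section of $E$ by Proposition \ref{prop:E}. So by (C) the integral is $O(\eps^2)$. Hence $q(x,x)=0$, and Lemma \ref{lem:hess}(iii) applies.
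\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}, given Theorem \ref{thm:main}]
The proof of Theorem \ref{thm:HK} replaces $\omega$ by an extremal symplectic connection, and by Lemma \ref{lem:flow} it does not change $\alpha$. Normalise the pair. Up to a constant, $S(\eta)-\Lambda_\eta\alpha$ lies in $\cP$, so Lemma \ref{lem:lift} gives (B). The same lemma shows that each $h\in\cP$ occurs in a potential $\eps^{-1}h+f+u$ of $\ft$, which is orthogonal to $e$. By (B) and (C), $\int(f+u)e\,d\nu=O(\eps^2)$. This gives (D).
\end{proof}

\subsection{Examples}

\begin{example}[Extremal fibres]
Let $B$ be a cscK manifold without holomorphic vector fields, and let $F$ be a direct sum of stable bundles, of total rank $r\geq2$. Let $X$ be the blow-up of $\pr(\cO\oplus F)$ along the section $\pr(\cO)$. Each K\"ahler class of the fibre contains a $U(r)$-invariant extremal metric, which is not cscK \cite{Calabi}. Together with a Hermitian metric on $F$, it gives a relatively extremal form with $\alpha=0$ and $\fg=\End F$. So Theorem \ref{thm:lift} applies.
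\end{example}

\begin{example}[Jumping automorphism groups]
Let $f:C'\to C$ be an \'etale double cover of a curve of genus at least two, with involution $\iota$. Let $B\subset\operatorname{Pic}^0(C')$ be a smooth curve of genus at least two, passing through the origin and not fixed pointwise by $\iota^*$. Give the Poincar\'e bundle a metric which is flat along $C'$, push it forward to $C\times B$, and let $X$ be the projectivisation. The curvature of $\cO(1)$ plus the hyperbolic metric of $C$ is relatively cscK over $B$. The fibre $\pr(f_*M)$ has no holomorphic vector fields when $\iota^*M\not\cong M$, but it has a $\C^*$-action when $M=\cO$. Here $\fg=0$ and $\fp=0$, and the equation $\Ric\eta-\alpha=-\eta$ is solvable on $B$. So Theorem \ref{thm:lift} applies.
\end{example}

\begin{example}[Failure of lifting]\label{ex:nolift}
In coordinates on the dual plane, let $Q=xz-y^2$ and $G=Q(Q+x^2)$. Let $U\subset H^0(\pr^2,\cO(4))$ be the hyperplane annihilated by $G$. It is base point free, because $G$ is not a fourth power. The kernel $F$ of $U\otimes\cO\to\cO(4)$ has rank $13$ and degree $-4$.

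We check that $F$ is stable by the method of \cite{Coanda}. A destabilising subsheaf of rank $j<13$ and degree $-t$ gives a nonzero section of $\Lambda^jF(t)$, with $0\leq13t\leq4j$. So $t\in\{0,1,2,3\}$, and $j\geq1,4,7,10$ respectively. But Green's vanishing theorem \cite[3.a.1]{Green} says that, for $t<4$, there is no such section when $j\geq h^0(\cO(t))=1,3,6,10$.

Thus $X=\pr(F)\to\pr^2$ satisfies all the hypotheses of Theorem \ref{thm:lift} except the last. The space $U$ is determined by $F$, as the space of quartics annihilating $H^1(F(-4))=\C$. Since $F$ is simple, the identity component of the automorphism group of $X$ is that of the stabiliser of $[G]$. This preserves both conics and their point of contact, and is the additive group $(x,y,z)\mapsto(x,y+tx,z+2ty+t^2x)$. It contains no circle, so an extremal metric on $X$ would be cscK. It is not reductive, so the Matsushima--Lichnerowicz theorem excludes such a metric.
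\end{example}

\section{The approximate solutions}\label{sec:approx}

Until Section \ref{sec:necessity}, we fix a normalised pair satisfying (A)--(D), and $T$ is maximal.

\subsection{Nearby pairs}
By ellipticity, each $h\in\cP$ can be completed to an element $(h,u)$ which is $q$-orthogonal to $\cE$. Choose a complement in $\cP$ of the potentials coming from $\ft$, and lift it linearly in this way to a space $\cN\subset\cP\oplus\cE$. By Lemma \ref{lem:hess}(iii), $q$ is positive definite on $\cN$.

For $s\in\cN$, let $\Psi_s$ and $\Phi_s$ be the time one flows, and $(\eta_s,\omega_s)$ the resulting pair. It satisfies $e_0=0$ and $(e_1)_B=0$. By Lemma \ref{lem:hess}(ii),
\begin{equation}\label{eq:nearby}
\cF_s(\Psi_s^*x)=-q(s,x)+O(|s|^2|x|)\quad\text{for }x\in\cN,\qquad p(e_1)=O(|s|^2).
\end{equation}
The second estimate holds in every $C^j$. Indeed, the section $(\Psi_s^{-1})^*p(e_1)\in\cE$ is smooth in $s$ and vanishes at $s=0$, and so does its derivative, since $q(\cN,\cE)=0$.

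From now on, $\Omega_\eps$ and all related notation refer to $(\eta_s,\omega_s)$, with
$$|s|\leq\eps^{2\delta/3}$$
for an exponent $\delta>0$ fixed in Proposition \ref{prop:first}. We take $\eps$ small, and all constants are independent of $\eps$ and $s$. Let $\cK$ be the space of functions spanned by the constants, $\Phi_s^*\cP$, and the potentials of the vertical elements of $\ft$. Orthogonality to $\cK$ refers to $d\nu_0$.

After the base coordinates are multiplied by $\eps^{-1/2}$, the metrics $\Omega_\eps$ have uniformly bounded geometry. We write $\|\cdot\|_{j,1/2}$ for the $C^{j,1/2}$-norm in these charts. Pointwise norms are those of $\Omega_\eps$, unless a subscript $\eta$ is shown or the tensor lives on $B$.

\subsection{The $k^{-1}$ term}

\begin{proposition}\label{prop:first}
There are $\delta\in(0,\frac14]$ and real $T$-invariant functions $\varphi_*$, continuous in $s$, with $\|d\varphi_*\|_{3,1/2}\leq C\eps^{3/4}$, such that $\Omega_\eps+\ddb\varphi_*$ satisfies $e\,d\nu=\eps f_*\,d\nu_0$, where
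$$\|f_*\|_{0,1/2}\leq C\eps^{-1/4},\qquad\|f_*\|_{L^{2n+2}}\leq C\eps^\delta,\qquad\sup|(f_*)_B|\leq C\eps^{3/4}.$$
\end{proposition}

\begin{proof}
For $\tau\in(0,1)$, put $u=(L_\V+\tau)^{-1}e_1$. This function is real and $T$-invariant, and $u_B=0$. Differentiating its equation in the base directions gives $\|u\|_{C^5(X)}\leq C\tau^{-M}$ for some fixed $M$. Take $\tau=\eps^{1/8M}$ and $\varphi_*=\eps u$. We have $L_\eps=L_\V+O(\eps)$ as differential operators on $X$, so Taylor's formula gives, in the norm $\|\cdot\|_{0,1/2}$,
$$f_*=e_1-L_\V u+O(\eps^{3/4})=\tau u+O(\eps^{3/4}).$$
It remains to bound $\tau u$ in $L^{2n+2}$. The operator $\tau(L_\V+\tau)^{-1}$ fixes $p(e_1)$, which is $O(|s|^2)=O(\eps^\delta)$. It is uniformly bounded on each fibrewise Sobolev space, so the image of $e_1-p(e_1)$ is bounded pointwise. Over $b\in B^\circ$, the function $e_1-p(e_1)$ is orthogonal to $\ker L_\V$. Its image therefore has $L^2(X_b)$-norm at most $C\min(1,\tau/\ell(b))$. By Lemma \ref{lem:loj}, this image is $O(\tau^{a/2})$ in $L^2(X)$, and hence $O(\tau^{a/(2n+2)})$ in $L^{2n+2}(X)$. This determines $\delta$.
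\end{proof}

\subsection{The linearisation: the model metric}
We record two consequences of \eqref{eq:blocks}. Let $\phi$ be a complex function and $w=\phi-\phi_B$. Since $\gamma=\eta+O(\eps)$ and $\bar v_j$ commutes with fibrewise means, the Poincar\'e inequality for $y$ on a fibre gives
\begin{equation}\label{eq:mixed}
\big\||\db_\Hh w|_\eta\big\|_{L^2(X_b)}\leq C\eps^{-1/2}\|D_\eps\phi\|_{L^2(X_b)}+C\eps\big\||\db_\Hh\phi|_\eta\big\|_{L^2(X_b)} .
\end{equation}
Averaging the horizontal block gives
\begin{equation}\label{eq:horiz}
(\eps\db_\Hh y)_B=\eps D_\eta\phi_B+O(\eps)\big(|D_\eps\phi|+\sqrt\eps|d\phi|\big)_B .
\end{equation}

\begin{lemma}\label{lem:gap}
Let $\phi$ and $\phi'$ be $T$-invariant complex functions whose sum is real and orthogonal to $\cK$. Then $\sqrt\eps\|d\phi\|\leq C(\|D_\eps\phi\|+\sqrt\eps\|d\phi'\|)$.
\end{lemma}

\begin{proof}
If not, there is a sequence $\eps\to0$, along which also $s\to0$, with $\|d\phi\|=1$, $\|D_\eps\phi\|=o(\sqrt\eps)$ and $\|d\phi'\|\to0$. Let $w=\phi-\phi_B$, and let $g$ be $\sqrt\eps\phi_B$ minus its mean. Then $g$ is bounded in $H^1(B)$, and $D_\eta g\to0$ by \eqref{eq:horiz}. So a subsequence converges in $H^2$ to a holomorphy potential $g_\infty$. By \eqref{eq:mixed}, $|\db_\Hh w|_\eta\to0$ in $L^2$. The vertical block now gives
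$$\|D_\V w+\sqrt\eps A(\nabla g)\|=o(\sqrt\eps).$$
By \eqref{eq:harm} the two summands are orthogonal. Hence $A(\nabla g_\infty)=0$ and $D_\V w\to0$.

For a fixed K\"ahler metric on $X$ we have $\|\partial w\|=\|\db w\|$. So $w$ is bounded in $H^1(X)$, and a subsequence converges in $L^2$ to some $w_\infty$. By the elliptic estimate on the fibres, $d_\V w$ converges too. The limit satisfies $D_\V w_\infty=0$ and $\db_\Hh w_\infty=0$, so it is smooth.

Since $\|d\phi'\|\to0$, both limits are real, $T$-invariant and orthogonal to $\cK$. But $g_\infty\in\cP$, and by Lemma \ref{lem:hess}(iii) $w_\infty$ is the potential of a vertical element of $\ft$. So both vanish, and $\|d\phi\|\to0$. This is a contradiction.
\end{proof}

We now introduce the weights. Put $\sigma=\delta/2$ and let $R\geq1$. For $b\in B$, let $r^2=R^2\eps+\varrho_b$. Here $\varrho_b$ is a smooth function which equals $|z|^2$ near $b$, in holomorphic normal coordinates, and is positive away from $b$. We choose it uniformly in $b$. Set
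$$\mu=r^{2\sigma-2n},\qquad\chi=r^2\mu\ \text{ if }n\geq2,\qquad\chi=C_0-r^{2\sigma}\ \text{ if }n=1,$$
where $C_0$ is large. Direct differentiation shows that, for every $\tau>0$,
\begin{equation}\label{eq:weights}
\begin{gathered}
-\Delta_\eta\chi\geq c_0\mu-C,\qquad|d\chi|_\eta\leq Cr\mu,\qquad|\Hess\chi|_\eta\leq C\mu,\\
r^2\mu\leq C\chi,\qquad\chi+r\mu\leq\tau\mu+C_\tau .
\end{gathered}
\end{equation}
The constants, with $c_0>0$, do not depend on $b$, $\eps$ or $R$, provided $R^2\eps\leq1$. Write $\|U\|_\chi^2=\int\chi|U|^2d\nu$, and similarly for $\mu$. The weight $\chi$ is bounded below and bounded in $L^{1+1/n}$, so
$$C^{-1}\|U\|\leq\|U\|_\chi\leq C\|U\|_{L^{2n+2}} .$$
It is also a Muckenhoupt $A_2$ weight, uniformly in the parameters. Hence pseudodifferential operators of order zero on $B$ are uniformly bounded for $\|\cdot\|_\chi$ \cite{CF}. Finally, multiplying the first inequality of \eqref{eq:weights} by $|G|^2$ and integrating by parts gives a Hardy inequality for tensors $G$ on $B$:
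\begin{equation}\label{eq:hardy}
\|G\|_\mu\leq C(\|\nabla^{\mathrm{LC}}G\|_\chi+\|G\|).
\end{equation}

\begin{lemma}\label{lem:weighted}
Fix $R$ sufficiently large. Suppose that $\phi$ is a $T$-invariant complex function, and that
\begin{equation}\label{eq:model}
(D_\eps\phi,D_\eps\zeta)=(U,D_\eps\zeta)+\sqrt\eps(Z,\nabla_\eps\zeta)
\end{equation}
for all complex functions $\zeta$. Then, for every $b$,
$$N(\phi):=\|D_\eps\phi\|_\chi+\sqrt\eps\|d\phi\|_\mu\leq C\mathcal R,\qquad\mathcal R:=\|U\|_\chi+\|Z\|_\chi+\|D_\eps\phi\|+\sqrt\eps\|d\phi\| .$$
\end{lemma}

\begin{proof}
\emph{The base component.} For a function $f$ on $B$, \eqref{eq:blocks} gives
\begin{equation}\label{eq:basefn}
D_\eps(\eps^{-1}f)=D_\eta f+O(\eps)|\Hess f|_\eta+O(1)|df|_\eta ,
\end{equation}
with the first term in the horizontal block. Also $\sqrt\eps|\nabla_\eps(\eps^{-1}f)|\leq C|df|_\eta$. Take $\zeta=\eps^{-1}f$ in \eqref{eq:model} and use \eqref{eq:horiz}. We find that $g=\eps\phi_B$ satisfies $D_\eta^*D_\eta g=\Hess^*G_2+d^*G_1$ on $B$, where
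$$|G_2|\leq C\big(|U|+\eps|D_\eps\phi|+\eps^{3/2}|d\phi|\big)_B,\qquad|G_1|\leq C\big(|U|+|Z|+|D_\eps\phi|\big)_B .$$
Apply the Green's operator. Then $\Hess g$ is the sum of an operator of order zero applied to $G_2$, an operator $\mathcal G$ of order $-1$ applied to $G_1$, and a smoothing operator applied to $dg$. By \eqref{eq:weights} and \eqref{eq:hardy},
$$\|\mathcal GG_1\|_\chi\leq\tau\|G_1\|_\chi+C_\tau\|G_1\|$$
for every $\tau>0$. This bounds $\|\Hess g\|_\chi$, and then \eqref{eq:hardy} bounds $\|dg\|_\mu$. With \eqref{eq:basefn} we obtain
\begin{equation}\label{eq:baseest}
N(\phi_B)\leq(\tau+C\eps)N(\phi)+C_\tau\mathcal R .
\end{equation}

\emph{The vertical component.} First let $w$ be real, with $w_B=0$. In a unitary frame for $\Omega_\eps$ we have
\begin{multline}\label{eq:ibp}
(D_\eps(\chi w),D_\eps w)=\int\Big(\chi|D_\eps w|^2-\Delta_\eps\chi\,|\nabla_\eps w|^2\\
-\chi_{k\bar j}w_jw_{\bar k}+\chi_{\bar j\bar k}(w_jw_k+ww_{jk})\Big)d\nu .
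\end{multline}
To see this, expand the left side by the Leibniz rule. The cross term is $2I$, where $I=\int\chi_{\bar j}w_{\bar k}w_{jk}$. Put $J=\int\chi_{\bar j}w_j\Delta_\eps w$. Integration by parts in $k$ gives $I=-\int\chi_{k\bar j}w_jw_{\bar k}-J$. On the other hand, writing $w_{\bar k}w_{jk}=\partial_j|\nabla_\eps w|^2-w_{j\bar k}w_k$ gives
$$I=-\int\Delta_\eps\chi\,|\nabla_\eps w|^2+\int\chi_{\bar j\bar k}w_jw_k+J.$$
Adding the two expressions proves \eqref{eq:ibp}.

By \eqref{eq:weights}, $-\Delta_\eps\chi\geq\eps(c_0\mu/2-C)$. The form $\ddb\chi$ is horizontal and of size $O(\eps\mu)$. The horizontal block of $D_\eps\chi$ is $O(\eps\mu)$, and its other blocks are $O(\eps r\mu)$. So the second line of \eqref{eq:ibp} is bounded by
$$C\eps\int\big(\mu|d_\Hh w|^2+r\mu|dw|^2+\mu|w||D_\eps w|\big)d\nu .$$
Now $\eps\mu\leq CR^{-2}\chi$. By \eqref{eq:mixed}, $\|d_\Hh w\|_\chi\leq C\|D_\eps w\|_\chi$, and the Poincar\'e inequality on the fibres gives $\|w\|_\mu\leq C\|dw\|_\mu$. So the first and third terms are at most $CR^{-1}N(w)^2$. The second is controlled by the last inequality of \eqref{eq:weights}. For $R$ large we obtain, with $c_1>0$,
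\begin{equation}\label{eq:coercive}
\Re(D_\eps w,D_\eps(\chi w))\geq c_1N(w)^2-C\eps\|dw\|^2 .
\end{equation}

Now let $w=\phi-\phi_B=w_1+iw_2$. The left side of \eqref{eq:coercive} is the sum of the same expressions for $w_1$ and $w_2$, plus cross terms involving the imaginary part of $L_\eps$. The $w_j$ are $T$-invariant, so $\{S,w_j\}=\{e,w_j\}=O(\eps)|dw_j|$. The cross terms are therefore $O(\eps)\|dw\|_\chi^2$, and \eqref{eq:weights} absorbs them. So \eqref{eq:coercive} holds for $w$, with new constants.

Take $\zeta=\chi w$ in \eqref{eq:model}, and move $D_\eps\phi_B$ to the right side. By \eqref{eq:weights},
$$\|\chi^{-1}D_\eps\zeta\|_\chi+\sqrt\eps\|\chi^{-1}\nabla_\eps\zeta\|_\chi\leq CN(w).$$
Hence \eqref{eq:coercive} gives $N(w)\leq C(\mathcal R+N(\phi_B))$. Combining this with \eqref{eq:baseest}, for small $\tau$, proves the lemma.
\end{proof}

\subsection{The linearisation: nearby metrics}
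Let $\Omega=\Omega_\eps+\ddb\varphi$ be $T$-invariant, with $\kappa=\|d\varphi\|_{3,1/2}$ small. Operators and products without a subscript now refer to $\Omega$, and $\cI$ is defined with $\Omega'=\Omega_\eps$.

Suppose $\int f\,d\nu_0=0$. Solving the Poisson equation for $f-f_B$ on the fibres, and for $f_B$ on $B$, gives a vector field $Z_f$ such that, for all $\zeta$,
\begin{equation}\label{eq:div}
\int f\bar\zeta\,d\nu_0=\sqrt\eps(Z_f,\nabla\zeta),\qquad\|Z_f\|_\chi\leq C\big(\eps^{-1/2}\|f\|_{L^{2n+2}}+\eps^{-1}\sup|f_B|\big).
\end{equation}

\begin{proposition}\label{prop:linear}
Let $\kappa$ be less than a fixed small constant. Suppose that $\psi$ is real, $T$-invariant and orthogonal to $\cK$, that $\lambda\in\cK$, and that
\begin{equation}\label{eq:linear}
(D\psi,D\zeta)+\int\lambda\bar\zeta\,d\nu_0=\sqrt\eps(Z,\nabla\zeta)
\end{equation}
for all complex $\zeta$. Then, for every $b$,
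$$\|D\psi\|_\chi+\sqrt\eps\|d\psi\|_\mu+\eps^{-1/2}|\lambda|\leq C\|Z\|_\chi .$$
\end{proposition}

\begin{proof}
\emph{The term $\lambda$.} Taking $\zeta=1$ shows that $\lambda$ has mean zero. Write $\lambda=\lambda_B+\lambda_\V$, and test \eqref{eq:linear} against $\cI(\eps^{-1}\lambda_B)$ and $\cI\lambda_\V$. We have $D\cI\lambda_\V=0$. By \eqref{eq:transfer} and the formula for $\nabla_\eps\hat x$ in the proof of Lemma \ref{lem:hess}, $D\cI(\eps^{-1}\lambda_B)=O(\sqrt\eps)|\lambda_B|$. Therefore
$$\eps^{-1}|\lambda_B|\leq C\big(\sqrt\eps\|D\psi\|+\|Z\|+\kappa\eps^{-1/2}|\lambda|\big),\qquad|\lambda_\V|\leq C\big(\sqrt\eps\|Z\|+\kappa|\lambda|\big).$$
It follows that
\begin{equation}\label{eq:mult}
\eps^{-1}|\lambda_B|+\eps^{-1/2}|\lambda_\V|\leq C(\sqrt\eps\|D\psi\|+\|Z\|).
\end{equation}
So $(D\psi,D\zeta)=\sqrt\eps(Z',\nabla\zeta)$, where $Z'=Z-Z_\lambda$, and $\|Z_\lambda\|_\chi$ is bounded by the right side of \eqref{eq:mult}.

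\emph{An interior estimate.} Put $U=D\psi$ and $|U|_1=|U|+|\nabla^{\mathrm{LC}}U|$. We claim that
\begin{equation}\label{eq:interior}
\big\||U|_1\big\|_\chi\leq C(\|U\|_\chi+\sqrt\eps\|Z'\|_\chi),
\end{equation}
and likewise without the weight. Let $\beta$ be the $(0,1)$-form dual to $\db^*U$. Since $U$ is symmetric and $\db U=0$, commuting derivatives shows that $\db\beta$ is a contraction of $U$ with the curvature, which is bounded. Also $\db^*\beta=L\psi$ is a divergence of $\sqrt\eps Z'$. The interior $H^{-1}\to L^2$ estimate for $\db+\db^*$ bounds $\beta$ in $L^2$ on a unit ball, in terms of $U$ and $\sqrt\eps Z'$ on a larger ball. The $L^2\to H^1$ estimate for $\db+\db^*$ then bounds $|U|_1$ in the same way. The values of $\chi$ on such balls are comparable, so summing proves the claim.

\emph{Passage to the model metric.} Put $\phi'=(\nabla\psi)(\varphi)$ and $\phi=\psi-\phi'$. By \eqref{eq:transfer}, with the two metrics exchanged,
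\begin{equation}\label{eq:back}
\nabla_\eps\phi=\nabla\psi+O(\kappa)|U|,\qquad D_\eps\phi=U+O(\kappa)|U|_1 .
\end{equation}
By the Bochner formula, $\|d\phi'\|\leq C\kappa(\|d\psi\|+\|U\|)$. So Lemma \ref{lem:gap} and \eqref{eq:interior} give $\sqrt\eps\|d\psi\|\leq C(\|U\|+\|Z\|)$. Taking $\zeta=\psi$ in \eqref{eq:linear} gives $\|U\|^2\leq C\sqrt\eps\|d\psi\|\|Z\|$. Hence
\begin{equation}\label{eq:global}
\|U\|+\sqrt\eps\|d\psi\|+\|D_\eps\phi\|+\sqrt\eps\|d\phi\|\leq C\|Z\| .
\end{equation}
With \eqref{eq:mult}, this bounds $\lambda$ and gives $\|Z'\|_\chi\leq C\|Z\|_\chi$.

Finally, test the equation for $\psi$ against $\cI\zeta$. By \eqref{eq:transfer},
$$(U,D_\eps\zeta)+(\db^*U,\cC(D_\eps\zeta))=\sqrt\eps\big(Z',\nabla_\eps\zeta+\cC(D_\eps\zeta)\big).$$
The two metrics differ by $O(\kappa)$. So, by \eqref{eq:back}, $\phi$ satisfies \eqref{eq:model} with data bounded pointwise by $C\kappa(|U|_1+\sqrt\eps|Z'|)$ and $C|Z'|$ respectively. Lemma \ref{lem:weighted}, \eqref{eq:interior} and \eqref{eq:global} give $N(\phi)\leq C(\kappa\|U\|_\chi+\|Z\|_\chi)$. Using \eqref{eq:back} again, together with $\eps\mu\leq C\chi$, we obtain the same bound for $\|U\|_\chi+\sqrt\eps\|d\psi\|_\mu$. For small $\kappa$, the term $\kappa\|U\|_\chi$ is absorbed.
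\end{proof}

\section{Solving the non-linear equation}\label{sec:nonlinear}

\subsection{Solving modulo a finite dimensional space}

\begin{proposition}\label{prop:modK}
There are smooth real $T$-invariant functions $\varphi$, and elements $\lambda\in\cK$, continuous in $s$, such that $\|d\varphi\|_{3,1/2}\leq C\eps^{3\delta/4}$ and $\Omega_\eps+\ddb\varphi$ satisfies $e\,d\nu=\lambda\,d\nu_0$. Moreover, for $x\in\Psi_s^*\cN$,
\begin{equation}\label{eq:obstruction}
\int\overline{\cI\hat x}\,\lambda\,d\nu_0=\eps\cF_s(x)+O(\eps^{1+\delta}|x|).
\end{equation}
\end{proposition}

\begin{proof}
For $t\in[0,1]$, we look for $T$-invariant $\varphi_t\in C^{4,1/2}$ and $\lambda_t\in\cK$ such that $\varphi_t-\varphi_*\perp\cK$, and such that $\Omega_\eps+\ddb\varphi_t$ satisfies
$$e\,d\nu=\big((1-t)\eps f_*+\lambda_t\big)d\nu_0 .$$
We start from $(\varphi_*,0)$ and work in the region $\|d\varphi_t\|_{3,1/2}<\eps^{\delta/2}$, $|\lambda_t|<\eps^{1+\delta/2}$. Solutions are smooth by elliptic regularity. In this region they satisfy $\|e\|_\chi\leq C\eps^{1+\delta/2}$ and $\sup|e|\leq C\eps^{3/4}$.

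By \eqref{eq:var}, the linearised equation for $(\psi,\dot\lambda)$, with right side $f$ of mean zero, is
$$(D\psi,D\zeta)+(e\nabla\psi,\nabla\zeta)+\int\dot\lambda\bar\zeta\,d\nu_0=\int f\bar\zeta\,d\nu_0 .$$
The velocity of the path corresponds to $f=\eps f_*$. Put
$$\mathcal B=\sup_b\big(\|D\psi\|_\chi+\sqrt\eps\|d\psi\|_\mu\big)+\eps^{-1/2}|\dot\lambda| .$$
Proposition \ref{prop:linear}, with $Z=Z_f-\eps^{-1/2}e\nabla\psi$, gives
$$\mathcal B\leq C\Big(\sup_b\|Z_f\|_\chi+\eps^{(1+\delta)/2}\sup|d\psi|\Big).$$
A unit ball centred over $b$ has $\nu$-measure comparable to $\eps^n$, and $\mu$ is comparable to $\eps^{\sigma-n}$ on it. The linearised operator annihilates constants. So the interior Schauder estimate on such balls gives
$$\|d\psi\|_{3,1/2}\leq C\big(\eps^{-(1+\sigma)/2}\mathcal B+\|f\|_{0,1/2}\big).$$
As $\sigma<\delta$, these two inequalities together bound $\mathcal B$ in terms of $f$ alone. In particular the linearisation is injective. It is Fredholm of index zero, so it is invertible.

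For $f=\eps f_*$, Proposition \ref{prop:first} and \eqref{eq:div} give $\|Z_f\|_\chi\leq C\eps^{1/2+\delta}$. Hence
$$\mathcal B\leq C\eps^{1/2+\delta},\qquad\|d\psi\|_{3,1/2}\leq C\eps^{3\delta/4},\qquad|\dot\lambda|\leq C\eps^{1+\delta}.$$
So the path given by the implicit function theorem stays well inside the region, and extends to $t=1$. It depends continuously on $s$.

To prove \eqref{eq:obstruction}, take $|x|=1$ and integrate \eqref{eq:var2}, with $\zeta=\hat x$, along the segment from $0$ to $\varphi_*$ and then along $\varphi_t$. The initial value of $\int\overline{\cI\hat x}\,e\,d\nu$ is $\eps\cF_s(x)+O(\eps^2)$. Both $D\cI\hat x$ and $\cC(D_\eps\hat x)$ are $O(\sqrt\eps)$, so the derivative is at most
$$C\sqrt\eps\big(\|D\psi\|+\sup|e|\,\|d\psi\|\big).$$
This is $O(\eps^{5/4})$ on the segment, and $O(\sqrt\eps\,\mathcal B)=O(\eps^{1+\delta})$ on the path.
\end{proof}

\subsection{The finite dimensional problem}

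\begin{proof}[Proof of Theorem \ref{thm:main}, (iii)$\Rightarrow$(i)]
Define $G(s)\in\cN^*$ by letting $G(s)(x)$ be $\eps^{-1}$ times the real part of the left side of \eqref{eq:obstruction}, evaluated at $\Psi_s^*x$. By \eqref{eq:nearby},
$$G(s)(x)=-q(s,x)+O(\eps^\delta|x|).$$
On the sphere $|s|=\eps^{2\delta/3}$ we therefore have $G(s)(s)<0$. By Brouwer's theorem, $G$ has a zero $s$ in the ball. If $\cN=0$, take $s=0$.

For this $s$, the function $\lambda$ is orthogonal to $\Re\cI\hat x$ for all $x\in\Psi_s^*\cN$. By the definition of $e$, it is also orthogonal to the constants and to the potentials of $\ft$ for the metric $\Omega_\eps+\ddb\varphi$. Choose bases of these spaces, and multiply by $\eps$ those functions which contain a term $\eps^{-1}h$. By the choice of $\cN$, the resulting functions differ by $o(1)$ from a basis of $\cK$. Hence $\lambda=0$, and $\eps^{-1}\eta_s+\omega_s+\ddb\varphi$ is $T$-extremal.

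As $\eps\to0$ we have $s\to0$. Also $\eta_s=\Phi_s^*\eta$, and $\omega_s-\omega$ is the $\ddb$ of a function tending smoothly to zero. So these metrics have adiabatic limit $(\eta,\omega)$.
\end{proof}

\subsection{Necessity of the conditions}\label{sec:necessity}
It is clear that (i) implies (ii). For the remaining implication we use the modified Mabuchi functional $\mathcal M$ on $T$-invariant potentials, whose differential is $\psi\mapsto-\int\psi\,e\,d\nu$. Berman and Berndtsson \cite[\S\S3--4]{BB} prove that if $\phi_t$ is the weak geodesic joining two smooth invariant K\"ahler potentials, then
\begin{equation}\label{eq:BB}
\mathcal M(\phi_1)-\mathcal M(\phi_0)\geq-\int\dot\phi_0\,e\,d\nu,
\end{equation}
where $e\,d\nu$ is computed at $\phi_0$. In particular, $T$-extremal metrics minimise $\mathcal M$.

\begin{proof}[Proof of Theorem \ref{thm:main}, (ii)$\Rightarrow$(iii)]
Write $\eta_k=\Phi_k^*\eta$ and $\Omega=\eps^{-1}\eta_k+\omega$, so that $\Omega^k=\Omega+\ddb\varphi$. We may assume that $\int\varphi_B\,\eta_k^n=0$. Put $\kappa=\sup|d\varphi|$, which tends to zero. Then
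$$|\varphi-\varphi_B|\leq C\kappa,\qquad|\varphi_B|\leq C\eps^{-1/2}\kappa .$$
Since $\ddb\varphi\to0$, the path $t\varphi-C\kappa^2t(1-t)$ is a subgeodesic for a suitable $C$. The weak geodesic from $0$ to $\varphi$ lies above this path, and it lies below $t\varphi$ by convexity. So its initial velocity is $\varphi+O(\kappa^2)$. Now use \eqref{eq:BB} and the minimising property of $\Omega^k$. For every invariant metric $\Omega'$ in the class we obtain
\begin{equation}\label{eq:almostmin}
\mathcal M(\Omega')-\mathcal M(\Omega)\geq-C\kappa\Big(\sup|e|+\eps^{-1/2}\sup\big|(e\,d\nu/d\nu_0)_B\big|\Big),
\end{equation}
where $e=e(\Omega)$. The expansions of Section \ref{sec:expansion} are uniform in $k$, because $\eta_k\to\eta$ smoothly. Since $(e_0)_B=0$, the right side of \eqref{eq:almostmin} is $o(1)$.

Take $\Omega'=\Omega+t\,\ddb e_0$ for small fixed $t$, where $e_0$ belongs to the pair $(\eta,\omega)$. Letting $k\to\infty$ gives $-t\int e_0^2\,d\nu_0+O(t^2)\geq0$. So $e_0=0$, and (A) holds by \eqref{eq:ABC}. Next take $\Omega'=\Omega+t\eps^{-1}\ddb(e_1)_B$. In the same way $-t\int(e_1)_B^2\,d\nu_0+O(t^2)\geq0$, so (B) holds.

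By Lemma \ref{lem:flow} with $u=0$, the pairs $(\eta_k,\omega)$ also satisfy $e_0=0$ and $(e_1)_B=0$. So the right side of \eqref{eq:almostmin} is in fact $o(\eps)$. Given $x=(h,u)\in\cP\oplus\cE$, let $\Omega'$ be the metric obtained by deforming $(\eta_k,\omega)$ for time $t$ along $(\Phi_k^*h,u)$. Dividing \eqref{eq:almostmin} by $\eps$ and letting $k\to\infty$ gives
$$\int_0^t\cF_\tau(\Psi_\tau^*x)\,d\tau\leq0$$
for both signs of $t$. Hence $\cF(x)=0$, which is (C) and (D).
\end{proof}

\end{document}
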